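\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Localization by pseudorandom potentials]{On localization by pseudorandom potentials at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In one dimension an arbitrarily weak random potential localizes all states. The same was predicted in 1988 for the deterministic potential $\lambda\cos(2\pi\alpha n^\rho)$ with $\rho>1$. We prove this on the half-line for every non-integer $\rho>1$ and all $\alpha,\lambda\neq0$. The Lyapunov exponent exists and is positive outside a set of energies of Hausdorff dimension zero, and for almost every boundary condition there is a basis of exponentially decaying eigenfunctions. For faster phases, such as $x^n$ with a typical $x>1$, we obtain localization for a prescribed boundary condition and any non-constant H\"older sampling function.
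\end{abstract}

\maketitle

\section{Introduction}

Given a bounded sequence $V:\N\to\R$ and $t\in\R$, let $H_t$ be the operator on $\ell^2(\N)$ defined by
$$(H_tu)(n)=u(n+1)+u(n-1)+V(n)u(n),\qquad u(0)=tu(1).$$
We say that $H_t$ is \emph{localized} if it has an orthonormal basis of exponentially decaying eigenfunctions. If $u$ solves the eigenvalue equation at energy $E$, then the vectors $U(n)=(u(n+1),u(n))^T$ satisfy $U(n)=M_{m,n}(E)U(m)$, where
$$M_{m,n}(E)=\begin{pmatrix}E-V(n)&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}E-V(m+1)&-1\\1&0\end{pmatrix}.$$
We say that $u$ \emph{decays at rate} $L$ if $n^{-1}\log\|U(n)\|\to-L$.

When the $V(n)$ are independent, identically distributed and non-constant, localization holds almost surely, however small the potential is. To find out how much randomness is needed for this, Griniasty and Fishman \cite{GF} studied the potentials
\begin{equation}\label{model}
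V(n)=\lambda\cos(2\pi\alpha n^\rho).
\end{equation}
Their work, together with that of Thouless \cite{Th} on the range $1<\rho<2$, led to the prediction that there is exponential localization at every coupling as soon as $\rho>1$. See also \cite{BF}.

For $0<\rho<1$ the model is well understood through the work of Stolz \cite{St1} and of Simon and Zhu \cite{SZ}. In that range there is absolutely continuous spectrum when $|\lambda|<2$. For non-integer $\rho>1$, Last and Simon \cite{LS} proved that there is no absolutely continuous spectrum. Kr\"uger showed that the essential spectrum is an interval \cite{K1}. He also expressed the density of states, and the upper Lyapunov exponent at almost every energy, as averages over skew-shifts \cite{K2}. Integer exponents $\rho\ge2$ lead to a single skew-shift, and for $\rho=2$ localization is known at large coupling for most parameters \cite{BGS}. To our knowledge the following question has remained open.

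\begin{question}\label{question}
Let $\rho>1$ be a non-integer. Does the potential \eqref{model} produce exponential localization for every $\lambda\neq0$?
\end{question}

Our first theorem answers it, with no arithmetic condition on the parameters.

\begin{theorem}\label{main}
Let $V$ be given by \eqref{model}, where $\alpha,\lambda\neq0$ and $\rho>1$ is not an integer. There is a Borel set $\mathcal E\subset\R$ of Hausdorff dimension zero such that for every $E\notin\mathcal E$ the limit
$$L(E)=\lim_{n\to\infty}\frac1n\log\|M_{0,n}(E)\|$$
exists and is positive. For every $t$, the continuous part of the spectral measure of $H_t$ is carried by $\mathcal E$. For Lebesgue almost every $t$ the operator $H_t$ is localized, and an eigenfunction with eigenvalue $E$ decays at rate $L(E)$.
\end{theorem}

Some boundary conditions have to be excluded. By \cite{Go,DMS}, there is a dense $G_\delta$ set of $t$ for which $H_t$ has no eigenvalue in its essential spectrum. For faster phases we can prescribe the boundary condition, and exclude a null set of potentials instead.

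\begin{theorem}\label{fast}
Let $f:\R/\Z\to\R$ be non-constant and H\"older continuous, and let $t\in\R$. Let $d_n=n^\kappa$ with $\kappa>0$, or $d_n=(\log n)^\kappa$ with $\kappa\ge200$. For Lebesgue almost every $x>1$, the operator $H_t$ with potential $V(n)=f(x^{d_n})$ is localized. An eigenfunction with eigenvalue $E$ decays at rate $\gamma(E)$, the Lyapunov exponent of the random potential $f(\xi_n)$ with $\xi_n$ independent and uniform on $\R/\Z$.
\end{theorem}

This covers $\lambda\cos(2\pi x^n)$ for every $\lambda\neq0$, and also phases of quasi-polynomial growth. The closest earlier result is that of Bourgain and Schlag \cite{BS} for the phases $2^nx$ at small coupling. We have not tried to optimize the number $200$.

Let us describe the proofs. On short stretches, $\alpha n^\rho$ looks modulo one like a polynomial of degree $\lfloor\rho\rfloor$ with uniformly distributed coefficients. This gives a polynomial rate of convergence for the density of states, which is enough for the limit $L(E)$ to exist. The use of the Thouless formula here follows \cite{SZ,K2}. For positivity we use the rare stretches on which the polynomial is nearly linear. There the potential resembles an almost Mathieu potential, a fact already exploited in \cite{LS}, and the stretch acts as a barrier if $E$ lies in a spectral gap. Barrier arguments go back to \cite{SS,KMP,St2}. Here barriers of length $\ell$ have frequency at least $\ell^{-C}$, and we deduce that $L(E+i\varepsilon)\ge(\log 1/\varepsilon)^{-C}$. Outside a zero-dimensional set, $L(E+i\varepsilon)-L(E)$ is at most a power of $\varepsilon$, so $L(E)>0$.

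For Theorem \ref{fast} we follow the scheme of \cite{BS}, in which a generalized eigenvalue is first approximated by an eigenvalue of an initial segment. We then condition on a short interval of parameters. This freezes the initial segment, while distant blocks still behave like independent random variables. Conditioning of this kind, combined with van der Corput's lemma, was applied to $(x^n)$ by Aistleitner and Baker \cite{AB}.

Our arguments say nothing about integer $\rho$. They also leave open the common strengthening of the two theorems.

\begin{conjecture}
Let $\rho>1$ be a non-integer and let $\lambda\ne0$. For almost every $\alpha$, the operator $H_0$ with potential \eqref{model} is localized.
\end{conjecture}

Most of Theorem \ref{main} holds for a general H\"older function $f$ on $\T=\R/\Z$. Put $k=\lfloor\rho\rfloor$. For $\omega=(\omega_0,\dots,\omega_k)\in\T^{k+1}$, let $H^\omega$ be the Schr\"odinger operator on $\ell^2(\Z)$ with potential
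$$V_\omega(j)=f\Big(\sum_{i=0}^k\omega_i\binom ji\Big).$$
Let $\nu$ be the density of states of this family with respect to Haar measure. It is the weak limit of the averaged eigenvalue distributions of the restrictions to $[1,N]$. Set
$$L(z)=\int\log|z-y|\,d\nu(y),\qquad Z_f=\bigcap_{\omega}\spec(H^\omega).$$

\begin{theorem}\label{general}
Let $V(n)=f(\alpha n^\rho)$, where $f:\T\to\R$ is H\"older continuous, $\alpha\neq0$, and $\rho>1$ is not an integer. For all $E$ outside a Borel set of Hausdorff dimension zero:
\begin{enumerate}
\item $n^{-1}\log\|M_{0,n}(E)\|\to L(E)$;
\item if $E\notin Z_f$, then $L(E)>0$.
\end{enumerate}
\end{theorem}

\subsection{Organization and notation}
Theorem \ref{general} is proved in Section \ref{s2}, and Theorem \ref{main} is deduced from it in Section \ref{s3}. Section \ref{s4} contains the proof of Theorem \ref{fast}. The letters $c,C$ denote positive constants that may change from line to line, and $X\ll Y$ means $|X|\le CY$. We write $e(y)=e^{2\pi iy}$. For an interval $\Lambda$ of integers, $H_\Lambda$ and $H^\omega_\Lambda$ are the restrictions of $H_0$ and $H^\omega$ to $\Lambda$.

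Let $\mu_t$ be the spectral measure of $H_t$ for the cyclic vector $\delta_1$. Let $u_E$ be the solution with $u_E(1)=1$ and $u_E(0)=t$. The functions $E\mapsto u_E(n)$ are orthonormal in $L^2(\mu_t)$, so $\sum n^{-2}u_E(n)^2$ is integrable. Hence
\begin{equation}\label{schnol}
|u_E(n)|\le C_E\,n\quad\text{for all }n\ge1,\text{ for $\mu_t$-almost every }E.
\end{equation}

\section{Proof of Theorem \ref{general}}\label{s2}

Throughout this section constants may depend on $f,\alpha,\rho$, and $a\in(0,1]$ is a H\"older exponent of $f$. The theorem will follow from two lemmas.

\begin{lemma}\label{rate}
Let $\Lambda$ be one of the intervals $[1,N]$, $[2,N]$, $[1,N-1]$, $[2,N-1]$. For every $1$-Lipschitz function $g:\R\to\R$,
$$\frac1{|\Lambda|}\tr g(H_\Lambda)-\int g\,d\nu\ll N^{-c}.$$
\end{lemma}

\begin{lemma}\label{barrier}
Let $E\in\R\setminus Z_f$. There is $c_E>0$ such that for all small $\varepsilon>0$,
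$$L(E+i\varepsilon)\ge c_E\,(\log 1/\varepsilon)^{-k(k+1)-1}.$$
\end{lemma}

We shall use that $V_\omega(j+1)=V_{S\omega}(j)$, where
$$S\omega=(\omega_0+\omega_1,\dots,\omega_{k-1}+\omega_k,\omega_k).$$
The map $S$ preserves Haar measure.

\subsection{Proof of Lemma \ref{rate}}
We may assume $g(0)=0$, so that $g$ is uniformly bounded on all spectra that occur. By Lidskii's inequality, for Hermitian matrices $B,B'$ the difference $|\tr g(B)-\tr g(B')|$ is at most the trace norm of $B-B'$. In particular, cutting one bond changes the trace by at most $2$. Cutting $\Lambda$ into blocks of length $\ell$ and averaging over the $\ell$ possible offsets gives
\begin{equation}\label{cut}
\frac1{|\Lambda|}\tr g(H_\Lambda)=\frac1N\sum_{n=1}^N\frac1\ell\tr g(H_{[n,n+\ell)})+O\Big(\frac1\ell+\frac\ell N\Big).
\end{equation}
Put $F(\omega)=\ell^{-1}\tr g(H^\omega_{[0,\ell)})$. Applying \eqref{cut} to $V_\omega$, integrating in $\omega$ and letting $N\to\infty$, we get
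\begin{equation}\label{cut2}
\int g\,d\nu=\int F\,d\omega+O(1/\ell).
\end{equation}

Let $\phi(y)=\alpha y^\rho$, let $\Delta$ be the forward difference, and let $\omega(n)=(\Delta^i\phi(n))_{i=0}^k\in\T^{k+1}$. For $0\le j<\ell$, Newton's formula gives
$$\phi(n+j)=\sum_{i=0}^k\binom ji\Delta^i\phi(n)+O(\ell^{k+1}n^{\rho-k-1}).$$
The average on the right of \eqref{cut} therefore equals
\begin{equation}\label{newton}
\frac1N\sum_{n=1}^NF(\omega(n))+O\big((\ell^{k+1}N^{\rho-k-1})^a\big).
\end{equation}

We claim that there is $c_0>0$ such that
\begin{equation}\label{weyl}
\frac1N\sum_{n=1}^Ne(h\cdot\omega(n))\ll N^{-c_0}\qquad(h\in\Z^{k+1},\ 0<|h|\le N^{c_0}).
\end{equation}
It suffices to treat sums over subintervals of $[Y,2Y]$ with $N^{1/2}\le Y\le N$. Let $i$ be the least index with $h_i\neq0$, let $r=k+1-i$, and put $\psi=\sum_jh_j\Delta^j\phi$. Since $\rho$ is not an integer, the term $j=i$ dominates both $\psi^{(r)}$ and $\psi^{(r+1)}$ on $[Y,2Y]$, the other terms being smaller by a factor $O(|h|/Y)$. Thus $\psi^{(r)}$ is monotone, and its modulus is comparable to $D=|h_i|Y^{\rho-k-1}$. If $c_0$ is small, then $Y^{-1+c}\le D\le Y^{-c}$. For $r=1$ the Kusmin--Landau inequality bounds the sum by $O(1/D)$. For $r\ge2$ van der Corput's derivative test \cite[Chapter V]{Ti} bounds it by a constant times
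$$YD^{1/(2^r-2)}+Y^{1-2^{2-r}}D^{-1/(2^r-2)}.$$
Both bounds are $O(Y^{1-c})$, which proves \eqref{weyl}.

The function $F$ is bounded, and $F(\omega)-F(\omega')\ll(\ell^k|\omega-\omega'|)^a$. Approximating it by its Fej\'er mean of order $K\le cN^{c_0}$, we find
$$\frac1N\sum_{n=1}^NF(\omega(n))-\int F\,d\omega\ll\ell^{ka}K^{-a/2}+K^{k+1}N^{-c_0}.$$
Take $K$ to be a small power of $N$, and $\ell$ a much smaller one. The lemma follows from this estimate and \eqref{cut}--\eqref{newton}. \qed

\subsection{Proof of Lemma \ref{barrier}}
We begin with an identity from Kotani theory \cite{Si}. Let $z=E+i\varepsilon$, and let $u$ be a non-zero solution of $H^\omega u=zu$ that is square summable at $+\infty$. It has no zeros. Put
$$W(n)=\sum_{j>n}|u(j)|^2,\qquad m_n=-\frac{u(n+1)}{u(n)}.$$
On $(n,\infty)$ we have $(H^\omega_{(n,\infty)}-z)^{-1}\delta_{n+1}=-u/u(n)$. Consequently
\begin{equation}\label{weylm}
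\im m_n=\frac{\varepsilon W(n)}{|u(n)|^2},\qquad W(n)\le\varepsilon^{-2}|u(n)|^2.
\end{equation}
The sequence $(m_n)$ is stationary, and for fixed $z$ both $\log|m_n|$ and $\log\im m_n$ are bounded. The Thouless formula, applied on each ergodic component, says that $L(z)=-\int\log|m_0|\,d\omega$. By \eqref{weylm},
$$\frac{W(n-1)}{W(n)}=1+\frac\varepsilon{\im m_n}=\frac{\im m_{n-1}}{|m_{n-1}|^2\im m_n},$$
and so
\begin{equation}\label{kotani}
2L(z)=\int\log\frac{W(n-1)}{W(n)}\,d\omega=\int\log\Big(1+\frac\varepsilon{\im m_0}\Big)d\omega .
\end{equation}
In particular $L\ge0$. For use in Section \ref{s3}, note that $\im m_0\le|m_0|$ and that $y\mapsto\log(1+\varepsilon e^y)$ is convex. Jensen's inequality thus gives
\begin{equation}\label{linear}
2L(E+i\varepsilon)\ge\log(1+\varepsilon).
\end{equation}
So far Haar measure could have been replaced by any $S$-invariant probability measure.

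Now choose $\omega^*$ such that $E$ is at distance $d>0$ from $\spec(H^{\omega^*})$. Constants may depend on $E$ for the rest of the proof. If $|\omega-\omega^*|\le c\ell^{-k}$, then $|V_\omega-V_{\omega^*}|\le d/2$ on $[-\ell,\ell]$. These $\omega$ form a set of measure at least $c\ell^{-k(k+1)}$.

For such an $\omega$, let $\widetilde H$ have potential $V_\omega$ on $[-\ell,\ell]$ and $V_{\omega^*}$ elsewhere. The distance from $z$ to $\spec(\widetilde H)$ is at least $d/2$. By the Combes--Thomas estimate, $|(\widetilde H-z)^{-1}(0,j)|\le Ce^{-c|j|}$, uniformly in $\varepsilon$. The vector $(\widetilde H-z)(1_{[-\ell,\ell]}u)$ is supported on the four sites $\pm\ell,\pm(\ell+1)$, and each of its entries has modulus at most $W(-\ell-2)^{1/2}$. It follows from this and \eqref{weylm} that
$$W(0)\le\varepsilon^{-2}|u(0)|^2\le C\varepsilon^{-2}e^{-2c\ell}\,W(-\ell-2).$$
Take $\ell=\lceil C'\log(1/\varepsilon)\rceil$ with $C'$ large, so that $W(0)\le W(-\ell-2)/2$. For every other $\omega$ we still have $W(0)\le W(-\ell-2)$. Summing \eqref{kotani} over $-\ell-1\le n\le0$, we obtain
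$$2(\ell+2)L(z)\ge c\,\ell^{-k(k+1)}\log2 ,$$
which proves the lemma. \qed

\subsection{Proof of Theorem \ref{general}}
Call a compactly supported probability measure $\mu$ on $\R$ a \emph{Frostman measure} if, for some $s\in(0,1]$, it satisfies $\mu(J)\ll|J|^s$ for all intervals $J$. Every Borel set of positive Hausdorff dimension carries such a measure. It is therefore enough to fix $\mu$ and prove both assertions for $\mu$-almost every $E$. Constants may now depend on $\mu$.

A dyadic decomposition in $|E-y|$ shows that
\begin{equation}\label{frostman}
\int\log\Big(1+\frac{\varepsilon^2}{(E-y)^2}\Big)d\mu(E)\ll\varepsilon^s\qquad(y\in\R,\ 0<\varepsilon\le1).
\end{equation}
Hence, if $P(z)=\int\log|z-y|\,d\nu'(y)$ for a compactly supported probability measure $\nu'$, then
\begin{equation}\label{smooth}
\int|P(E+i\varepsilon)-P(E)|\,d\mu(E)\ll\varepsilon^s,
\end{equation}
uniformly in $\nu'$.

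For $\Lambda$ as in Lemma \ref{rate}, put $L_\Lambda(z)=|\Lambda|^{-1}\log|\det(z-H_\Lambda)|$. That lemma gives $L_\Lambda(E+i\varepsilon)-L(E+i\varepsilon)\ll N^{-c}/\varepsilon$. Applying \eqref{smooth} to $L_\Lambda$ and $L$ with $\varepsilon=N^{-c/2}$, we find
$$\|L_\Lambda-L\|_{L^1(\mu)}\ll N^{-cs/2}.$$
If $p$ is a large integer, this is summable along $N=j^p$. So $L_\Lambda(E)\to L(E)$ along that sequence for $\mu$-almost every $E$. Up to sign, the entries of $M_{0,N}(E)$ are the four determinants $\det(E-H_\Lambda)$. This proves (1) along $N=j^p$. Since $(j+1)^p/j^p\to1$ and $\log\|M_{0,N}(E)\|$ has bounded increments, (1) holds along all integers.

By \eqref{smooth}, the series $\sum_j2^{js/2}|L(E+i2^{-j})-L(E)|$ converges for $\mu$-almost every $E$. If such an $E$ lies outside $Z_f$, then Lemma \ref{barrier} gives
$$L(E)\ge c_E\,j^{-k(k+1)-1}-2^{-js/2}>0$$
for large $j$. This proves (2). \qed

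\section{Proof of Theorem \ref{main}}\label{s3}

The special form of the cosine enters only through the next proposition.

\begin{proposition}\label{gaps}
If $f(y)=\lambda\cos2\pi y$ with $\lambda\ne0$, then $Z_f$ has Hausdorff dimension zero.
\end{proposition}

The family $H^\omega$ contains the constant potentials $\pm\lambda$, so $Z_f\subset\{0\}$ when $|\lambda|\ge2$. Assume from now on that $0<|\lambda|<2$. The family also contains the almost Mathieu operators, with potentials $\lambda\cos2\pi(\theta+\beta j)$. Let $\nu_\beta$ be their density of states, averaged over $\theta$. Let $N_\beta$ be its distribution function, and let $L_\beta(z)=\int\log|z-y|\,d\nu_\beta(y)$. The measure $\nu_\beta$ has no atoms. Its support is the union of the spectra over $\theta$, and so contains $Z_f$. We use three known results.

\begin{itemize}
\item[(a)] If $\beta$ is irrational, then $L_\beta=0$ on the support of $\nu_\beta$ (Bourgain and Jitomirskaya \cite{BJ}).
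\item[(b)] If $\beta\in(0,1)$ is Diophantine, that is, neither rational nor Liouville, then all gaps allowed by gap labelling are open (Avila and Jitomirskaya \cite{AJ}). In particular $\{E:N_\beta(E)=\beta\}$ is an interval of positive length.
\item[(c)] Gap labels are locally constant \cite{JM,DF}. If $E$ lies outside the support of $\nu_b$, then there are integers $m,l$ with $N_\beta(E)=m\beta+l$ for all $\beta$ near $b$.
\end{itemize}

The argument for \eqref{cut2} shows that $\int g\,d\nu_\beta-\int g\,d\nu_b\ll1/\ell+\ell|\beta-b|$ for all $\ell$ and all $1$-Lipschitz $g$. Therefore
\begin{equation}\label{holder}
\int_\R|N_\beta-N_b|\,dE\ll|\beta-b|^{1/2}.
\end{equation}
As there are no atoms, $N_\beta(E)$ is jointly continuous.

\begin{lemma}\label{crossing}
For each $E\in Z_f$ there is a non-Diophantine $b\in[0,1]$ with $N_b(E)=b$.
\end{lemma}

\begin{proof}
Let $G$ be the set of $\beta\in[0,1]$ such that $N_\beta(E')\ge\beta$ for some $E'<E$. It contains $0$. Let $b=\sup G$. Continuity gives $N_b(E)\ge b$. Strict inequality would force $b<1$ and put points to the right of $b$ in $G$. Thus $N_b(E)=b$.

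Suppose that $b$ is Diophantine. By (b) we can choose an interior point $E_1$ of $\{N_b=b\}$. It lies outside the support of $\nu_b$, so $E_1\ne E$. By (c) and the irrationality of $b$, we have $N_\beta(E_1)=\beta$ for all $\beta$ near $b$.

If $E_1<E$, then $G$ contains a neighbourhood of $b$, which is impossible. If $E_1>E$, take $\beta\in G$ close to $b$, and $E'<E$ with $N_\beta(E')\ge\beta=N_\beta(E_1)$. Then $\nu_\beta$ vanishes on $(E',E_1)$, contrary to $E\in Z_f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gaps}]
Suppose that $Z_f$ carries a Frostman measure $\mu$ with exponent $s$. For a closed interval $B\subset[0,1]$ of small length $\eta>0$, consider the compact set
$$Z_B=\{E\in Z_f:N_b(E)=b\text{ for some }b\in B\}.$$
We will show that
\begin{equation}\label{ZB}
\mu(Z_B)\ll\eta^{s/16}.
\end{equation}
The non-Diophantine numbers have Hausdorff dimension zero. They can therefore be covered by intervals $B$ with $\sum|B|^{s/16}$ arbitrarily small. So \eqref{ZB} and Lemma \ref{crossing} give $\mu(Z_f)=0$, a contradiction.

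Assume that $Z_B$ is non-empty, with least element $E_-$ and greatest element $E_+$. Fix an irrational $\beta\in B$, and put
$$\delta=\eta^{1/4},\qquad r=\eta^{1/16},\qquad\varepsilon=r^2/2.$$
By \eqref{holder} and monotonicity, every $E\in Z_B$ satisfies $N_\beta(E-\delta)\le\beta+C\delta$ and $N_\beta(E+\delta)\ge\beta-C\delta$. Hence the possibly empty interval $J=[E_-+\delta,E_+-\delta]$ has $\nu_\beta(J)\ll\delta$.

Let $Z'=Z_B\cap[E_-+2r,E_+-2r]$. The inequality \eqref{linear} applies to $L_\beta$. Together with (a), it gives for $E\in Z'$
$$\frac{3\varepsilon}4\le2\big(L_\beta(E+i\varepsilon)-L_\beta(E)\big)=\int\log\Big(1+\frac{\varepsilon^2}{(E-y)^2}\Big)d\nu_\beta(y).$$
Points $y\notin J$ are at distance at least $r$ from $E$, so they contribute at most $\varepsilon^2/r^2=\varepsilon/2$. Integrating the remaining part over $Z'$ and using \eqref{frostman}, we get
$$\varepsilon\mu(Z')\ll\nu_\beta(J)\ll\delta.$$
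Thus $\mu(Z')\ll\eta^{1/8}$. Since $\mu(Z_B\setminus Z')\ll r^s$, this proves \eqref{ZB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal E$ be the union of $Z_f$ and the exceptional set of Theorem \ref{general}. It has dimension zero, and outside it the limit $L(E)$ exists and is positive.

Let $E\notin\mathcal E$. The one-step transfer matrices are bounded, so Ruelle's deterministic form of the Oseledets theorem \cite{Ru} applies. It gives a solution that decays at rate $L(E)$, while every linearly independent solution grows exponentially. By \eqref{schnol}, for $\mu_t$-almost every $E\notin\mathcal E$ the solution $u_E$ is the decaying one, and so $E$ is an eigenvalue. There are only countably many eigenvalues. Hence the continuous part of $\mu_t$ is carried by $\mathcal E$.

Finally, $H_t=H_0+t\langle\delta_1,\cdot\rangle\delta_1$. The spectral averaging formula \cite{SW} says that $\int_\R\mu_t\,dt$ is Lebesgue measure. Thus $\mu_t(\mathcal E)=0$ for almost every $t$. For such $t$ the spectrum is pure point and no eigenvalue lies in $\mathcal E$.
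\end{proof}

\section{Proof of Theorem \ref{fast}}\label{s4}

Write $x=e^y$. It suffices to treat $y\in[A,A+1]$ for a fixed $A>0$. Let $I$ be the interval $|E|\le2+\|f\|_\infty+|t|$. Both choices of $(d_n)$ are increasing, and for large $n$ they satisfy
\begin{equation}\label{growth}
\begin{gathered}
d_n\ge(\log n)^{200},\qquad d_{n+1}-d_n\ge1/n,\\
d_m\ge(\log n)^{100}d_n\quad\text{whenever }\log m\ge(\log n)^{3/2}.
\end{gathered}
\end{equation}
These are the only properties of $(d_n)$ that we use.

We need the following facts about the random potential $f(\xi_n)$; see \cite{Ts,BDF}. The function $\gamma$ is continuous and positive on $I$. Moreover, for every $\varepsilon>0$ there are $c,C>0$ such that
\begin{equation}\label{ldt}
\mathbb P\big(\big|\log\|M_{0,n}(E)\|-n\gamma(E)\big|>\varepsilon n\big)\le Ce^{-cn}\qquad(E\in I,\ n\ge1).
\end{equation}

Call a site $m$ \emph{$(\ell,E,\varepsilon)$-good} if
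$$\big|\log\|M_{p,q}(E)\|-(q-p)\gamma(E)\big|\le\varepsilon\ell$$
for $(p,q)=(m-\ell,m)$, $(m,m+\ell)$ and $(m-\ell,m+\ell)$. Fix $0<\varepsilon<\frac1{12}\min_I\gamma$. For large $N$ put
$$\ell=\lfloor(\log N)^2\rfloor,\qquad\ell_1=\ell^3,\qquad N_1=\lceil\exp((\log N)^{3/2})\rceil.$$
Let $\Sigma_N(y)\subset I$ be the set of eigenvalues of the restrictions of $H_t$ to the intervals $[1,m]$ with $m\le N$. It has at most $N^2$ elements.

\begin{proposition}\label{good}
For almost every $y\in[A,A+1]$, the following hold for all large $N$.
\begin{enumerate}
\item For every $E\in I$, some site $m\in[N/2,N]$ is $(\ell_1,E,3\varepsilon)$-good.
\item If $E\in I$ is within $\frac12e^{-\ell^2}$ of $\Sigma_N(y)$, then every site $m\in[2N_1,N_1^4]$ is $(\ell,E,3\varepsilon)$-good.
\end{enumerate}
\end{proposition}

The next lemma transfers \eqref{ldt} to our potential. It is a local and quantitative form of complete uniform distribution; compare \cite{NT,ABTY}.

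\begin{lemma}\label{cubes}
Let $b$ and $n$ be sufficiently large, with $b\le(\log n)^{19}$. Let $J\subset[A,A+1]$ be an interval with $|J|\ge\exp(-d_n/b^2)$. Divide $\T^b$ into cubes of side $1/\lceil e^b\rceil$. If $y$ is uniform on $J$, then the probability that $(e^{d_{n+j}y})_{j=1}^b$ lies in a given cube is at most twice the volume of that cube.
\end{lemma}

\subsection{Proof of Lemma \ref{cubes}}
Let $h\in\Z^b\setminus\{0\}$ and $\psi(y)=\sum_jh_je^{d_{n+j}y}$. Discarding zero terms, write $\psi'(y)=\sum_{j=1}^pc_je^{s_jy}$, where $p\le b$ and $|c_j|\ge1$. By \eqref{growth}, we have $s_1\ge d_n$ and $s_{j+1}-s_j\ge1/(2n)$. Define
$$R_i(y)=\sum_{j=i}^pc_j\prod_{l<i}(s_j-s_l)\,e^{(s_j-s_i)y}.$$
Then $\psi'=e^{s_1y}R_1$, and $|R_i'|\ge|R_{i+1}|$ for $y\ge0$. The function $R_p$ is a constant of modulus at least $(2n)^{-b}$.

A non-zero real exponential sum with $q$ terms has fewer than $q$ real zeros. So for $D>0$ the set $\{y\in J:|R_{i+1}(y)|\ge D\}$ consists of $O(b)$ intervals. On each of them, $|R_i|<D\eta$ holds on a set of length at most $2\eta$. By downward induction on $i$, for any $0<\eta<1$ we have
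$$|\psi'|\ge e^{Ad_n}(\eta/2n)^b$$
on $J$, outside a set of measure $O(b^2\eta)$. Take $\eta=e^{-Ad_n/(3b)}$. The lower bound is then at least $e^{Ad_n/3}$.

The set $\{y\in J:|\psi'(y)|\ge e^{Ad_n/3}\}$ splits into $O(b)$ intervals on which $\psi'$ is monotone. On each, van der Corput's lemma bounds the integral of $e(\psi)$ by $e^{-Ad_n/3}$. Since $d_n\ge b^{10}$, we conclude that for large $b$
$$\frac1{|J|}\Big|\int_Je(\psi(y))\,dy\Big|\le Cb^2\exp\Big(\frac{d_n}{b^2}-\frac{Ad_n}{3b}\Big)\le e^{-b^4}.$$

Apply the Erd\H os--Tur\'an--Koksma inequality with frequencies up to $K=\lceil e^{3b^2}\rceil$. The probability of any cube differs from its volume by at most
$$C^b\big(K^{-1}+(2K+1)^be^{-b^4}\big)\le e^{-2b^2}.$$
Each of our cubes has volume at least $e^{-2b^2}$, and the lemma follows. \qed

\subsection{Proof of Proposition \ref{good}}
We first note that goodness is stable. Suppose that the energy and the phases $e^{d_jy}$ in a block of length $2\ell$ are changed by at most $e^{-\ell^2}$. The transfer matrices have norm at least $1$, and they change by at most $C^\ell e^{-a\ell^2}$, where $a$ is a H\"older exponent of $f$. Also $\gamma$ is uniformly continuous on $I$. So for large $\ell$, a good site remains good if its tolerance is increased by $\varepsilon$. The same holds with $\ell_1$ in place of $\ell$.

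We apply Lemma \ref{cubes} with $b=2\ell_1^3\le2(\log N)^{18}$ in both parts.

(1) Let $n=\lceil N/2\rceil$, and consider the sites $n+(2i-1)\ell_1$ for $1\le i\le\ell_1^2$. Their goodness at scale $\ell_1$ depends on disjoint blocks of $(n,n+b]$. Fix $E\in I$. For independent uniform phases, \eqref{ldt} shows that the probability that none of these sites is $(\ell_1,E,\varepsilon)$-good is at most $e^{-c\ell_1^3}$.

Suppose that for some $y$ none of the sites is $(\ell_1,E,2\varepsilon)$-good. By stability, the whole cube containing its phase vector lies in the event just considered. By Lemma \ref{cubes} with $J=[A,A+1]$, such $y$ have measure at most $2e^{-c\ell_1^3}$.

Sum this over an $e^{-\ell_1^2}$-dense subset of $I$ with $O(e^{\ell_1^2})$ points, and use stability in $E$. We find that (1) fails on a set of measure $O(e^{\ell_1^2-c\ell_1^3})$. This is summable in $N$.

(2) Divide $[A,A+1]$ into $\lceil e^{(A+3)d_N}\rceil$ equal intervals $J$, and choose a point $y_J$ in each. On $J$, every phase $e^{d_jy}$ with $j\le N$ varies by at most $e^{-d_N}$. Hence, for $y\in J$, each point of $\Sigma_N(y)$ is within $Ce^{-ad_N}\le\frac12e^{-\ell^2}$ of the fixed set $\Sigma_N(y_J)$.

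Let $E'\in\Sigma_N(y_J)$ and $m\in[2N_1,N_1^4]$, and put $n=m-\ell\ge N_1$. By \eqref{growth}, $d_n/b^2\ge(A+4)d_N$, so Lemma \ref{cubes} applies on $J$. Arguing as in (1), we see that $m$ fails to be $(\ell,E',2\varepsilon)$-good for a proportion at most $Ce^{-c\ell}$ of the points of $J$.

Sum over $E'$, $m$ and $J$, and use stability in the energy. We find that (2) fails on a set of measure $O(N^2N_1^4e^{-c\ell})$. This is also summable in $N$, and the Borel--Cantelli lemma completes the proof. \qed

\subsection{Proof of Theorem \ref{fast}}
For $M_1,M_2\in\mathrm{SL}_2(\R)$ and $w\in\R^2$ we have
$$\|M_2M_1\|\,\|w\|\le\|M_1\|\,\|M_2w\|+\|M_2\|\,\|M_1^{-1}w\|.$$
To see this, let $v,v'$ be unit vectors, and put $p=M_1v$ and $q=M_2^{-1}v'$ in the identity
$$\det(p,q)\,w=\det(w,q)\,p+\det(p,w)\,q.$$
Here $|\det(w,q)|\le\|M_2w\|$ and $|\det(p,w)|\le\|M_1^{-1}w\|$, while the maximum of $|\det(p,q)|$ over $v,v'$ is $\|M_2M_1\|$.

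It follows that if $m$ is $(\ell,E,3\varepsilon)$-good, then every solution at energy $E$ satisfies
\begin{equation}\label{step}
\|U(m)\|\le e^{-(\gamma(E)-6\varepsilon)\ell}\big(\|U(m-\ell)\|+\|U(m+\ell)\|\big).
\end{equation}
The same is true with $\ell_1$ in place of $\ell$.

Fix $y$ for which Proposition \ref{good} holds along a sequence $\varepsilon\to0$. Let $E\in I$ be such that $u=u_E$ satisfies the bound in \eqref{schnol}, and let $N$ be large. Part (1) of the proposition and \eqref{step} give a site $m\le N$ with $|u(m+1)|\ll_E Ne^{-c\ell_1}$. The restriction of $u$ to $[1,m]$ has norm at least $1$, and it solves the eigenvalue equation on $[1,m]$ with error $|u(m+1)|$. Since $\ell_1=\ell^3$, the energy $E$ is within $\frac12e^{-\ell^2}$ of $\Sigma_N(y)$. By part (2), all sites in $[2N_1,N_1^4]$ are $(\ell,E,3\varepsilon)$-good.

Let $N_1^2\le n\le N_1^3$, and put $r=\lfloor(n-2N_1)/\ell\rfloor$. Starting at $n$, we can apply \eqref{step} $r$ times without leaving $[2N_1,2n]$. This gives
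$$\|U(n)\|\ll_E n\big(2e^{-(\gamma(E)-6\varepsilon)\ell}\big)^r\le e^{-(\gamma(E)-6\varepsilon-o(1))n}.$$
In the other direction, $\|U(n-r\ell)\|\ge e^{-CN_1}$. Each of the following $r$ blocks has a transfer matrix whose inverse has norm at most $e^{(\gamma(E)+3\varepsilon)\ell}$. Hence
$$\|U(n)\|\ge e^{-(\gamma(E)+3\varepsilon+o(1))n}.$$

As $N$ varies, the ranges $[N_1^2,N_1^3]$ cover all large $n$. Letting $\varepsilon\to0$, we conclude that $u_E$ decays at rate $\gamma(E)$. This applies to every eigenvalue, and by \eqref{schnol} it applies to $\mu_t$-almost every $E$. Thus $\mu_t$ is carried by the eigenvalues, and $H_t$ is localized. Since $A>0$ was arbitrary, Theorem \ref{fast} follows. \qed

\end{document}
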